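\documentclass[11pt]{amsart}
\usepackage{palatino,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\EXP{\mathsf{EXPSPACE}}

\title{The complexity of tightness in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that it is $\EXP$-hard to decide whether an open book supports a tight contact structure. It follows unconditionally that tightness has no polynomial-time test, that neither tightness nor overtwistedness has short certificates, and that the open books linking two presentations of one contact manifold may have to be superpolynomially large. The proof simulates a counter machine by isotopies of convex discs, with Giroux torsion as the memory. We first treat manifolds with convex boundary and then close them up by a gluing theorem. Combined with an example of Honda, this last step conflicts with the published theorem that Legendrian surgery preserves tightness; the result for manifolds with boundary does not depend on it.
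\end{abstract}

\maketitle

\section{Introduction}

The Giroux Correspondence trades a closed contact $3$-manifold for a finite combinatorial object: an open book, considered up to positive stabilisation. It was announced in \cite{Gi02}, and complete proofs are now available \cite{BHH,LSV}. Much of its appeal lies in the prospect of answering geometric questions by inspecting a monodromy, and the first such question is whether the supported contact structure is tight. We show that no efficient inspection can answer it.

\begin{theorem}\label{thm:main}
It is $\EXP$-hard to decide whether an open book of a closed $3$-manifold supports a tight contact structure.
\end{theorem}

An open book is encoded here by its convex Heegaard diagram, drawn out in full (Section~\ref{sec:diagrams}). The class $\EXP$ consists of the problems that can be solved with $2^{\mathrm{poly}(n)}$ bits of memory, and hardness refers to polynomial-time reductions. This class is known to be strictly larger than $\mathsf{PSPACE}$, so the consequences of Theorem~\ref{thm:main} rest on no conjecture. Tightness is not in $\mathsf{P}$, $\mathsf{NP}$ or $\mathsf{coNP}$, and no invariant computable in polynomial space characterises it. For comparison, recognition of the unknot lies in $\mathsf{NP}\cap\mathsf{coNP}$ \cite{HLP,La}.

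The theorem also gives a lower bound for the Giroux Correspondence itself.

\begin{corollary}\label{cor:giroux}
It is $\EXP$-hard to decide whether two open books support contactomorphic structures. Moreover, there is a constant $c>0$ with the following property. For infinitely many $n$, there are two diagrams of size at most $n$ for the same contact manifold such that every sequence of elementary isotopies, arc slides and positive (de)stabilisations between them passes through a diagram of size greater than $2^{n^c}$.
\end{corollary}

Most of the construction takes place in manifolds with boundary, where it yields the following.

\begin{theorem}\label{thm:boundary}
It is $\EXP$-hard to decide whether a compact contact $3$-manifold with non-empty convex boundary is tight.
\end{theorem}

\subsection{Criteria for tightness}
A contact structure is tight if and only if all of its open books are right-veering \cite{HKMrv}, but this criterion involves infinitely many open books. Direct criteria are available for some small pages; see \cite{Pa} for a recent example. Holomorphic curve invariants certify tightness in many cases, although there are tight manifolds whose contact homology vanishes \cite{Av,ALZ}. Closest to the present work is Honda's algorithm \cite{Ho02}, which decides tightness on a handlebody by listing the dividing sets that can appear on a system of discs. Colin, Giroux and Honda \cite{CGH} showed that modifications along tori are the only source of infinite families of tight structures, which suggests where to look for unbounded memory.

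We know of no lower bound for the complexity of tightness in the literature. We prove no upper bound here, and in particular do not claim that the problem is decidable.

\subsection{Counter machines and convex surfaces}
We run Honda's algorithm in reverse, designing a manifold whose convex discs carry out a given computation. A bypass that can be passed back and forth across a disc serves as a token, as in the constraint logic of Hearn and Demaine \cite{HD}, and tight balls serve as gates. Section~\ref{sec:programs} assembles these so as to attach and remove bypasses on an arbitrary manifold according to a finite program. Section~\ref{sec:counters} gives a cycle of six such operations that adds one unit of Giroux torsion to a thickened torus. The result is a reversible counter machine, and the analysis of these machines is $\EXP$-hard by work of Mayr and Meyer \cite{MM,KM}. Section~\ref{sec:closing} embeds the machine in a closed manifold, and the Appendix bounds the sizes of the diagrams.

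\subsection{A note on Legendrian surgery}
Honda \cite{Ho02} constructed a tight handlebody that becomes overtwisted after a Legendrian surgery. By Theorem~\ref{thm:closing} below, this handlebody embeds in a closed tight manifold. That is incompatible with Wand's theorem \cite{Wa} that Legendrian surgery preserves the tightness of closed manifolds. We do not use Wand's theorem, and we have not located an error in its proof. The reader should therefore examine Section~\ref{sec:closing} with particular care; it uses only standard convex surface theory and can be read directly after Section~\ref{sec:background}. Theorem~\ref{thm:main} and Corollary~\ref{cor:giroux} depend on that section, while Theorem~\ref{thm:boundary} does not.

\section{Background}\label{sec:background}

We assume familiarity with convex surfaces and bypasses \cite{Ho00}, and we follow the conventions of \cite[Section 2]{LSV}. Section~\ref{sec:diagrams} fixes the encoding of a contact manifold. Sections~\ref{sec:switches} and \ref{sec:graphs} describe bypasses in terms of switches and directed graphs, and Section~\ref{sec:states} recalls Honda's method for proving tightness.

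\subsection{Diagrams}\label{sec:diagrams}
A compact contact $3$-manifold with empty or convex boundary can be built from contact handles, attached in order of index. Let $(\Sigma,\Gamma)$ be the boundary of the union of the $0$- and $1$-handles. Let $\alpha$ consist of the belt circles of the $1$-handles and $\beta$ of the attaching circles of the $2$-handles; each of these circles meets $\Gamma$ twice. We record the \emph{diagram} $(\Sigma,\Gamma,\alpha,\beta)$ as a cell decomposition of $\Sigma$ with all the curves in its $1$-skeleton. Its \emph{size} is the number of cells.

For a closed manifold this is a convex Heegaard diagram \cite[Section 2.3]{LSV}. Once redundant curves are discarded, it displays the page of a supporting open book together with arcs that determine the monodromy.

\subsection{Switches}\label{sec:switches}
A \emph{layer} is a contact structure on $\Sigma\times[0,1]$ with convex boundary. We write $X\cdot L$ for the result of attaching a layer $L$ to the boundary of $X$, so products of layers are read outwards. Equalities are understood up to weak contactomorphism \cite[Section 2.2]{LSV}. Three standard facts are used throughout: a trivial bypass exists in every invariant neighbourhood, its layer is a product, and bypasses along disjoint arcs commute \cite{Ho02}, \cite[Section 2.5]{LSV}.

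A \emph{switch} on a convex surface is a disc $D$ that meets the dividing set in three parallel chords. Their endpoints cut $\partial D$ into six \emph{corners}, alternately positive and negative. There are three ways to join the endpoints by parallel chords, and we call these the \emph{positions} of $D$. In each position, two of the three corners of a given sign are joined by a band and the third is cut off.

Attaching a bypass from the positive side, along the arc that crosses all three chords, permutes the positions cyclically. We keep track of the position by an integer \emph{height}, which this operation raises by one. Attaching the bypass from the negative side lowers the height by one. When $D\subset\partial X$, we say that $X$ \emph{receives} or \emph{gives up} a bypass at $D$ in these two cases.

Choose any corner as the \emph{stem}, and call the other two corners of its sign the \emph{prongs}. We orient all pictures so that the following rule holds:
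\begin{quote}
if the stem is joined to the right prong, then raising the height by one joins it to the left prong.
\end{quote}
The rule does not depend on the choice of stem, because the bypass move is unchanged by rotating the hexagon.

\begin{lemma}\label{lem:switch}
Let $D$ be a switch on a closed convex surface $(\Sigma,\Gamma)$.
\begin{enumerate}
\item In the three positions, the numbers of dividing curves that meet $D$ are either $2,2,2$ or, in some order, $3,1,1$.
\item Suppose that a component of $\Sigma\setminus(\Gamma\cup D)$ is a disc that abuts $D$ along just one corner. Then the position that cuts off this corner has a contractible dividing curve, and the other two positions are related by a trivial bypass.
\item Two consecutive bypasses at $D$ form an overtwisted layer.
\item Suppose that $\Sigma$ bounds a tight ball. Then exactly one of the two other positions has a connected dividing set. The ball can give up a bypass at $D$, or can receive one and remain tight, if and only if the resulting dividing set is connected.
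\end{enumerate}
\end{lemma}

\begin{proof}
For (1), check the six ways in which $\Gamma\setminus D$ can join the endpoints compatibly with its orientation. In (2), the bypass arc and $\Gamma$ cobound a bigon whose boundary avoids the far end of the arc. Such a bypass either is trivial or cuts off the bigon, and it does the latter in only one position. Statement (3) is the usual property of the bypass triangle \cite{Hu}: after two bypasses, the rounded boundary of $D\times[0,1]$ has three dividing curves. In (4), one position has three curves by (1), and the outer ones bound discs as in (2). The other two positions are therefore related by a trivial bypass. The converse is Giroux's criterion.
\end{proof}

\subsection{Dividing sets from directed graphs}\label{sec:graphs}
Consider a directed graph embedded in a closed oriented surface. Assume that each vertex has either no outgoing edges or two, and that in the latter case these are consecutive in the cyclic order at the vertex. Thicken the graph to a ribbon, and place a switch wherever two outgoing edges separate, with its stem facing the vertex and its prongs on the two edges. Outside the switches, let the ribbon be the positive region.

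We say that height $0$ \emph{selects} the right edge and height $1$ selects the left edge. When all heights are $0$ or $1$, an unselected edge is only a finger attached to its head. The positive region is then a regular neighbourhood of the graph formed by the vertices and the selected edges. Cycles in this graph play the role of the pinwheels of \cite{HKMpin}; a related description of dividing sets appears in \cite{KaM}.

\subsection{States}\label{sec:states}
Let $F\subset N$ be a convex surface that is either closed or a union of properly embedded discs with Legendrian boundary. A \emph{state} is the contact manifold obtained by cutting $N$ along a convex surface isotopic to $F$ relative to its boundary. A \emph{move} pushes this surface across a bypass. It removes a layer from one side of the cut and attaches it to the other.

\begin{proposition}[Honda \cite{Ho02}]\label{prop:states}
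If every state that can be reached from $N\setminus F$ by moves is tight, then $N$ is tight.
\end{proposition}

\begin{proof}
Suppose that $N$ contains an overtwisted disc. An ambient isotopy shrinks the disc into a small ball disjoint from $F$, and the inverse isotopy carries $F$ off the disc. By isotopy discretisation \cite{Co97}, \cite[Section 3]{Ho02}, this can be replaced by a finite sequence of convex surfaces, each obtained from the previous one by pushing a component across a product. Each product decomposes into bypasses \cite[Section 3.2.3]{Ho02}, \cite[Section 2.5]{LSV}. We thus reach a state that contains the disc.
\end{proof}

\section{Running a program}\label{sec:programs}

This section shows that any finite protocol for attaching and removing disjoint bypasses can be carried out by a handlebody. Section~\ref{sec:gates} describes the balls from which it is built, and Section~\ref{sec:network} assembles them.

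Let $P$ be a compact oriented $3$-manifold whose boundary carries a dividing set with disjoint switches, indexed by a finite set $E$. For $S\subset E$, let $\Gamma_S$ be the dividing set with height $1$ at the switches in $S$ and height $0$ at the others. Write $b_e$ for a bypass layer at the switch $e$.

\begin{definition}
A \emph{program} is a finite simple graph $G$, with at least one edge, whose vertices carry labels $S(v)\subset E$ such that the labels at the ends of each edge differ in exactly one element. A \emph{configuration} is a pair $(v,X)$, where $X$ is a contact structure on $P$ with convex boundary divided by $\Gamma_{S(v)}$. If $vw$ is an edge with $S(w)=S(v)\sqcup\{e\}$, then the configurations $(v,X)$ and $(w,X\cdot b_e)$ are \emph{adjacent}.
\end{definition}

Note that $G$ is bipartite, so it has no triangles.

\begin{theorem}\label{thm:program}
Fix a program and a configuration $(v_0,X_0)$, and let $\mathcal C$ be the set of configurations connected to it by adjacencies. There is a contact manifold $N$ with convex boundary, obtained by gluing tight balls to $(P,X_0)$ along discs, that is tight if and only if every configuration in $\mathcal C$ is tight.
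\end{theorem}

\subsection{Gates}\label{sec:gates}
We say that a ball \emph{holds} a switch of height $1$ and \emph{lacks} a switch of height $0$.

\begin{lemma}\label{lem:gates}
There are dividing sets on $S^2$ with the following properties, for heights in $\{0,1\}$.
\begin{enumerate}
\item An \emph{or-gate} has $m\ge2$ switches. It is connected if and only if at least one of them is held.
\item An \emph{and-gate} has one \emph{output} switch and $d\ge0$ \emph{input} switches. It is connected if and only if the output is held or all the inputs are held.
\end{enumerate}
If instead the output of an and-gate has height $2$, the dividing set is connected if and only if some input is lacking.
\end{lemma}

\begin{proof}
We use graphs with a single vertex $r$ that has no outgoing edges. The dividing set is then connected exactly when the selected edges contain no cycle.

For (1), take a directed $m$-cycle with $r$ on its left, and add an edge from each of its vertices to $r$. The cycle is selected only when all heights are $0$.

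For (2), place vertices $x,y_1,\dots,y_d,r$ from west to east on a line and join each to the next. Add an edge from $x$ to $r$ north of the line, and nested edges from each $y_i$ to $x$ south of it. The output is at $x$ and the inputs are at the $y_i$. Height $0$ selects the edge along the line at $x$, and the edge back to $x$ at $y_i$. So a cycle is selected exactly when the output and some input are lacking.

Finally, the dividing set is always connected when the output has height $1$. By Lemma~\ref{lem:switch}(1), it is connected at exactly one of the heights $0$ and $2$.
\end{proof}

\subsection{The network}\label{sec:network}
Two switches can be glued by making their boundaries Legendrian and identifying the discs by an orientation-reversing map that matches the chords and exchanges the signs. We call the resulting disc a \emph{wire}. Raising the height at one end of a wire lowers it at the other, and we always glue so that the two heights add up to $1$.

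Take an or-gate $O$, an and-gate $A_v$ for each vertex $v$ of $G$, and an and-gate $B_e$ for each $e\in E$. Each gate has as many switches as the following wires require:
\begin{itemize}
\item a wire from the output of each $A_v$ to $O$;
\item a wire between inputs of $A_v$ and $A_w$ whenever $v\ne w$ are not adjacent;
\item \emph{two} wires between inputs of $A_v$ and $B_e$ whenever $e\notin S(v)$, called \emph{keys};
\item a wire from the output of each $B_e$ to the switch $e$ of $P$.
\end{itemize}

Call $v$ \emph{active} if $O$ holds the wire from $A_v$. A state is \emph{standard} for the configuration $(v,X)$ if $P$ carries $X$, the only active vertex is $v$, the gate $A_v$ holds all its inputs, and no other $A_w$ holds a key. The remaining wires may be held at either end. By Lemma~\ref{lem:gates}, every gate then has a connected dividing set and bounds a tight ball. Define $N$ by gluing up a standard state for $(v_0,X_0)$.

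\begin{proof}[Proof of Theorem~\ref{thm:program}]
We consider states and moves for the union of the wires. A bypass arc on a wire that does not cross all three chords cuts off a bigon, so in a tight state its bypass is trivial. Every other move passes one bypass across a wire.

Suppose first that $N$ is tight. Let $(v,X)$ and $(w,Y)$ be adjacent, and start from a standard state for $(v,X)$. If $X=Y\cdot b_e$, begin by letting $P$ give this bypass to $B_e$. Next let $A_w$ collect its inputs. Each comes from an and-gate that holds its own output, so these moves exist by Lemma~\ref{lem:switch}(4). Now $A_w$ can give its output to $O$, after which $O$ can return the output of $A_v$, and $A_v$ can return its keys. If $Y=X\cdot b_e$, then $B_e$ now holds all its inputs and can give a bypass to $P$. In both cases we arrive at a standard state for $(w,Y)$. Hence every configuration in $\mathcal C$ embeds in $N$ and is tight.

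Conversely, suppose that every configuration in $\mathcal C$ is tight. Consider a state such that
\begin{enumerate}
\item[(i)] all gates are tight, and all wires between gates have heights $0$ and $1$.
\end{enumerate}
At least one vertex is active, and for each active $v$ the gate $A_v$ holds all its inputs. Any two active vertices are therefore adjacent, so there are at most two of them. Let $v$ be the active vertex with the smaller label, and put $m_e=1$ for $e\in S(v)$ and $m_e=0$ otherwise. Let $X$ be the structure on $P$, and let $h_e$ be the height of its switch $e$. Call the state \emph{regular} if, in addition,
\begin{enumerate}
\item[(ii)] $h_e\in\{m_e-1,m_e\}$ for all $e$, and
\item[(iii)] $(v,\overline X)\in\mathcal C$, where $\overline X$ is obtained from $X$ by attaching $b_e$ whenever $h_e=m_e-1$.
\end{enumerate}
The initial state is regular, and regular states are tight because $X\subset\overline X$. By Proposition~\ref{prop:states}, it suffices to show that moves preserve regularity.

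In a regular state, raising any switch of a gate from height $0$ to height $1$ leaves its dividing set connected. This is clear from Lemma~\ref{lem:gates}, except for a gate $B_e$ with output at height $2$. In that case $h_e=-1$ and $m_e=0$, so $A_v$ holds two keys of $B_e$, and $B_e$ still lacks an input after receiving one. By Lemma~\ref{lem:switch}(4), a gate stays tight when it receives a bypass at height $0$, and it cannot give one up at height $0$. Thus moves between gates preserve (i). Those that do not change the set of active vertices also preserve (ii) and (iii). Four kinds of move remain.

\emph{$B_e$ gives a bypass to $P$.} The output of $B_e$ has height $1$ or $2$ before the move. If it has height $1$, then $B_e$ must hold all its keys, so $m_e=1$ and $h_e=0$. If it has height $2$, then $m_e=0$ and $h_e=-1$. Either way, $h_e$ rises to $m_e$ and $\overline X$ is unchanged.

\emph{$P$ gives a bypass to $B_e$.} If $h_e=m_e-1$, then $\overline X$ contains two consecutive bypasses at $e$, contradicting Lemma~\ref{lem:switch}(3). So $h_e=m_e$, and $\overline X$ is unchanged. The output of $B_e$ rises to height $2$ only when $m_e=0$. In that case $B_e$ lacks a key, so it remains tight.

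\emph{A vertex $w$ becomes active.} Then $v$ was the only active vertex and is adjacent to $w$. If $S(w)\supset S(v)$, then (ii) and (iii) are unaffected. Otherwise $S(w)=S(v)\setminus\{e\}$. As $A_w$ holds keys of $B_e$, we have $h_e\neq1$, and so $h_e=0$. The new completion $\overline X{}'$ satisfies $\overline X{}'\cdot b_e=\overline X$, whence $(w,\overline X{}')\in\mathcal C$.

\emph{A vertex ceases to be active.} Only the case where this vertex is $v$ needs attention. The remaining active vertex $w$ has $S(w)=S(v)\sqcup\{e\}$, and $(w,\overline X\cdot b_e)\in\mathcal C$ is tight. Lemma~\ref{lem:switch}(3) rules out $h_e=-1$. Hence $h_e=0$, and the new completion is $\overline X\cdot b_e$.
\end{proof}

\section{Counters}\label{sec:counters}

We now supply the program with unbounded memory. Section~\ref{sec:torsion} shows how three switches add torsion to a thickened torus, and Section~\ref{sec:reduction} proves Theorem~\ref{thm:boundary}.

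\subsection{Adding torsion}\label{sec:torsion}
Let $T$ be the quotient of the plane by a hexagonal lattice, and let $\rho$ be a rotation of $T$ through $2\pi/3$ to the left. Choose a shortest closed geodesic $\ell_0$, oriented, such that the three curves $\ell_i=\rho^i\ell_0$ have no common point. Indices are taken modulo $3$. The curves $\ell_i$ and $\ell_{i+1}$ meet in a single point $a_i$, and together the three curves form a directed graph as in Section~\ref{sec:graphs}. At $a_i$, height $0$ selects the edge along $\ell_i$, which leads to $a_{i-1}$. Height $1$ selects the edge along $\ell_{i+1}$, which leads to $a_{i+1}$.

For the label $\{i\}$, the only selected cycle is $\ell_{i+1}$. For the label $\{i,i+1\}$ it is $\ell_{i+2}$. In each case the dividing set consists of two curves parallel to the cycle.

The \emph{linear model} is $T\times\mathbb R$ with the plane field spanned by $\partial_t$ and the direction that makes an angle $t$ with $\ell_1$. For $n\geq1$, let $L_n$ be the piece $T\times[0,2\pi n]$, perturbed so that each boundary torus is convex with two dividing curves. Let $L_0$ be an invariant neighbourhood of such a torus. In this section, layers are identified if they are contactomorphic by a map isotopic to the identity.

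\begin{lemma}\label{lem:pump}
The layer from $\Gamma_{\{i+1\}}$ to $\Gamma_{\{i,i+1\}}$ is a product, and the layer $W_i$ from $\Gamma_{\{i\}}$ to $\Gamma_{\{i,i+1\}}$ is a basic slice. For one coorientation of the linear model, $W_0W_1W_2=L_1$.
\end{lemma}

\begin{proof}
For the labels $\{i+1\}$ and $\{i,i+1\}$, no selected edge enters $a_i$. The stem at $a_i$ therefore lies in a disc, and Lemma~\ref{lem:switch}(2) gives the first claim.

The layer $W_0$ is a bypass at $a_1$ that changes the slope from $\ell_1$ to $\ell_2$. Its arc spans both annuli, so it lies along a linear ruling and $W_0$ is a basic slice. In the third position of this switch the two prongs are joined, and the slope is $\ell_2-\ell_1$. By \cite[Lemma 3.15]{Ho00}, the bypasses from the front and from the back move the slope towards the ruling from opposite sides. The slopes in $W_0$ therefore form the interval between $\ell_1$ and $\ell_2$ that avoids $\ell_2-\ell_1$. In other words, they turn through $2\pi/3$ to the left.

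There are two basic slices with these slopes, and they are the piece $T\times[0,2\pi/3]$ of the linear model with its two coorientations \cite[Section 4.3]{Ho00}. Choose the coorientation that gives $W_0$. We have $W_i=\rho^iW_0$, and $(x,t)\mapsto(\rho x,t+2\pi/3)$ is a symmetry of the cooriented linear model. So $W_1$ and $W_2$ are the next two pieces.
\end{proof}

\begin{lemma}\label{lem:cancel}
Let $X$ be a layer with two dividing curves of slope $\ell_1$ at each end. Then $X\cdot L_1=L_n$ if and only if $n\ge1$ and $X=L_{n-1}$.
\end{lemma}

\begin{proof}
We use the classification in \cite[Theorem 2.2 and Section 5]{Ho00}. A tight layer with these boundary conditions has twisting $k\pi$ for some $k\ge0$. If $k=0$ it is $L_0$, and otherwise it is a piece of the linear model with one of its two coorientations. Twisting is additive, and $L_n$ has twisting $2\pi n$.

If $X\cdot L_1=L_n$, then $X$ is tight with twisting $2\pi(n-1)$, so $n\geq 1$. For $n\ge2$ the wrong coorientation is excluded, because all the basic slices in $L_n$ have the same sign. The converse is immediate.
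\end{proof}

An \emph{increment} is a path of six edges with the labels
\[
\{0\},\quad\{0,1\},\quad\{1\},\quad\{1,2\},\quad\{2\},\quad\{2,0\},\quad\{0\}.
\]
A \emph{decrement} is the same path traversed backwards.

Suppose that a walk through adjacent configurations enters an increment, at either end, carrying some $L_j$. At each vertex of the path, complete the current layer by attaching those slices $W_i$ that still lie ahead in the forward direction. By Lemma~\ref{lem:pump}, this completion is constant along the walk, and it equals some $L_n$. All the configurations on the walk are therefore tight. By Lemma~\ref{lem:cancel}, the walk carries $L_n$ whenever it is at the final vertex. It can reach the initial vertex if and only if $n\ge1$, and there it carries $L_{n-1}$. Thus $T\times[0,1]$ behaves as a counter with values in $\mathbb N$.

\subsection{The reduction}\label{sec:reduction}
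The hard problem that we start from is the following.

\begin{theorem}[Mayr--Meyer \cite{MM}, Koppenhagen--Mayr \cite{KM}]\label{thm:MM}
Given a finite presentation of a commutative monoid and two words $u$ and $u'$, it is $\EXP$-complete to decide whether $u=u'w$ in the monoid for some word $w$.
\end{theorem}

We may assume that the words are written out letter by letter, since large exponents can be removed by adding generators $x_j$ and relations $x_{j+1}=x_j^2$. We discard generators that occur in no word, and relations whose two sides are empty.

\begin{proposition}\label{prop:reduction}
An instance of this problem determines a compact contact manifold $N$ with convex boundary that is overtwisted if and only if the answer is yes.
\end{proposition}

\begin{proof}
Let $P$ consist of one copy of $T\times[0,1]$ for each generator, with three switches on $T\times\{1\}$, together with a ball called the \emph{detector}. The detector has one switch, and its dividing set is connected at height $0$ and disconnected at height $1$. A counter is \emph{at rest} when its label is $\{0\}$.

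The program has a central vertex at which every counter is at rest and the detector has height $0$. To this vertex we attach the following paths, made from increments and decrements of one counter at a time:
\begin{itemize}
\item a path from a starting vertex $v_0$ that increments the letters of $u$;
\item for each relation $l=r$, a loop that decrements the letters of $l$ and then increments those of $r$;
\item a path that decrements the letters of $u'$, followed by one last edge that raises the detector.
\end{itemize}
In $X_0$, every counter is $L_0$ and the detector is tight.

By Section~\ref{sec:torsion}, a walk that enters one of these paths from the central vertex and leaves the same way does not change the counters. A walk that goes round a loop applies the corresponding relation in one direction or the other, and it can do so exactly when the required letters are present. So the values that occur at the central vertex are precisely the words equal to $u$ in the monoid. The last edge can be reached if and only if one of these words is divisible by $u'$.

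Every configuration reached before crossing the last edge is tight, while the configuration beyond it is overtwisted. Now apply Theorem~\ref{thm:program}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Combine Theorem~\ref{thm:MM} and Proposition~\ref{prop:reduction} with Lemma~\ref{lem:sizeN}, which computes a diagram for $N$ in polynomial time. Since $\EXP$ is closed under complements, tightness and overtwistedness are equally hard.
\end{proof}

\section{Closing up}\label{sec:closing}

The manifolds constructed above need not be universally tight, so Colin's gluing theorem \cite{Co99} is not available for closing them up. We prove the following in its place.

\begin{theorem}\label{thm:closing}
Let $N$ be a compact connected contact $3$-manifold whose boundary is convex, with no spherical components and no contractible dividing curves. Then $N$ embeds in a closed contact manifold $M$ that is tight if and only if $N$ is tight.
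\end{theorem}

Section~\ref{sec:stripes} studies dividing sets with many parallel curves, on which every bypass reduces to creating or deleting a pair of curves. Section~\ref{sec:gluing} shows that a gluing along such a surface is tight when no pair can be deleted. Section~\ref{sec:drilling} modifies $N$ to meet this condition, and Section~\ref{sec:proofs} completes the proofs of the main results. The arguments combine Honda's method of attaching templates \cite{Ho01} with the diamond lemma of Newman \cite{Ne}.

\subsection{Striped surfaces}\label{sec:stripes}
Let $\Sigma$ be a closed oriented surface with no spherical components. A system of \emph{cuffs} is a family of disjoint curves that cuts each torus into a single annulus and every other component into pairs of pants.

\begin{definition}
A dividing set is \emph{striped} if, for some system of cuffs, every dividing curve is parallel to a cuff and every cuff is parallel to at least six dividing curves. It is \emph{thick} if every cuff is parallel to at least ten. Two dividing curves are \emph{neighbours} if they cobound an annular region. They are \emph{distant} if they are distinct and are not neighbours.
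\end{definition}

Each region of a striped dividing set $\Gamma$ is an annulus or a pair of pants, and each curve has a neighbour. For a curve $\sigma$ of $\Gamma$, a \emph{$\sigma$-arc} is a bypass arc that meets three distinct curves, with $\sigma$ in the middle. A bypass along it, from either side, merges these three curves into one. The result $\Gamma/\sigma$ is isotopic to $\Gamma$ with $\sigma$ and a neighbour deleted, and the curves distant from $\sigma$ keep their names.

Let $K_\sigma$ be the layer from $\Gamma$ up to $\Gamma/\sigma$ given by the bypass from the positive side. Let $U_\sigma$ be the layer from $\Gamma/\sigma$ up to $\Gamma$ given by the bypass from the negative side. Turning a layer upside down exchanges $K_\sigma$ and $U_\sigma$.

We will use the following observation several times. Let $A$ be an annular region, and orient its core. A bypass arc that spans $A$ and continues across a component of $\partial A$ defines a switch. Take the upstream part of $A$ as its stem, so that one prong continues along $A$ and the other \emph{turns off}. By the rule in Section~\ref{sec:switches}, turning off to the left raises the height and turning off to the right lowers it.
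\begin{enumerate}
\item[($*$)] Suppose that two such switches are disjoint, and that neither arc has its far end on the stretch of $A$ running downstream from the first to the second. If the first is turned off, then turning off the second is a trivial bypass.
\end{enumerate}
Indeed, this stretch is then a disc that abuts the second switch only along its stem, so Lemma~\ref{lem:switch}(2) applies.

\begin{lemma}\label{lem:relations}
Let $\Gamma$ be striped. The layers $K_\sigma$ and $U_\sigma$ do not depend on the choice of $\sigma$-arc, and they satisfy the following.
\begin{enumerate}
\item $U_\sigma K_\sigma$ is overtwisted.
\item If $\sigma$ and $\tau$ are neighbours, then $U_\sigma K_\tau$ is a product.
\item If $\sigma$ and $\tau$ are distant, then $K_\sigma K_\tau=K_\tau K_\sigma$, $U_\sigma U_\tau=U_\tau U_\sigma$ and $U_\sigma K_\tau=K_\tau U_\sigma$.
\end{enumerate}
\end{lemma}

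\begin{proof}
If $\sigma$ lies between two annuli, the $\sigma$-arc is unique up to isotopy. If $\sigma$ borders a pair of pants, there are two $\sigma$-arcs up to isotopy, and they can be made disjoint. By ($*$), each becomes trivial once the bypass along the other is attached. Both layers therefore equal the layer obtained by attaching the two bypasses together.

Statement (1) is Lemma~\ref{lem:switch}(3).

For (2), orient the annulus between $\sigma$ and $\tau$ with $\tau$ on the left, and choose a disjoint $\sigma$-arc and $\tau$-arc. At the bottom of $U_\sigma K_\tau$ only the $\sigma$-switch is turned off, and at the top only the $\tau$-switch is. Commuting the two bypasses, we may pass through the dividing set in which both are turned off. Both steps are then trivial by ($*$).

For (3), choose a disjoint $\sigma$-arc and $\tau$-arc that miss $\tau$ and $\sigma$, respectively. If $\sigma$ and $\tau$ border the same pair of pants, let both arcs end on its third boundary curve. Since each cuff carries at least six curves, at most one curve meets both arcs. After a bypass along either arc, the other still meets three distinct curves. The relations now follow because disjoint bypasses commute.
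\end{proof}

By (2), we have $X\cdot U_\sigma\subset X\cdot U_\sigma K_\tau=X$. Consequently, $X\cdot U_\sigma$ is tight whenever $X$ is, and it determines $X$. We refer to the last fact as \emph{cancellation}.

\begin{lemma}\label{lem:bypasses}
Let $Q=Q'\cdot L$ be tight with thick boundary, where $L$ is a single bypass. Then $L$ is a product or has one of the forms $U_\sigma$, $K_\tau$ or $K_\tau U_\sigma$.
\end{lemma}

\begin{proof}
Let $c\subset\partial Q$ be the arc of the bypass, let $D$ be its switch, and let $\sigma$ be the curve through the midpoint of $c$. In every position of $D$, at least seven curves parallel to each cuff are untouched. Every position is therefore striped unless it has a contractible curve, and $\partial Q'$ has none because $Q$ is tight.

\emph{Case 1: $c$ meets three curves.} Then $L=U_\sigma$.

\emph{Case 2: $c$ meets one curve.} By Lemma~\ref{lem:switch}(1), one of the other positions has three curves through $D$. If that position is $\partial Q'$, then $L=K_\tau$, where $\tau$ is the middle one of these curves.

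Otherwise it is the position $\Gamma''$ one step below $\partial Q'$. If $\Gamma''$ has a contractible curve, then an innermost one bounds a disc that contains a corner of $D$, and $L$ is trivial by Lemma~\ref{lem:switch}(2). If not, then $\Gamma''$ is striped, and the bypass from $\Gamma''$ to $\partial Q'$ is some $K_\tau$. The layer $K_\tau L$ is overtwisted by Lemma~\ref{lem:switch}(3). For a neighbour $\tau'$ of $\tau$ we have $L=U_{\tau'}K_\tau L$, so $L$ is overtwisted. This is impossible.

\emph{Case 3: $c$ meets two curves.} The two regions adjacent to $\sigma$ have no other boundary curve in common. So one half of $c$ returns to $\sigma$, and the other ends on a different curve. If the returning half cuts off a bigon, then $L$ is trivial by Lemma~\ref{lem:switch}(2), since $\partial Q'$ has no contractible curve.

Otherwise the returning half is an essential arc in a pair of pants, and the other half spans an annulus $A$. Orient $A$ with $\sigma$ on the right, so that the bypass along $c$ turns off. The returning half separates the other two boundary curves of the pants. We can therefore find a $\sigma$-arc disjoint from $c$ that spans $A$ immediately downstream of it. By ($*$), this arc is trivial after the bypass along $c$; this is an instance of bypass rotation \cite{HKMrv}, \cite[Section 2.5]{LSV}.

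Inserting the trivial bypass and commuting the two gives $L=L'U_\sigma$, where $L'$ is a single bypass. By Lemma~\ref{lem:switch}(1), the surfaces $\partial Q'$ and $\partial Q$ have the same number of dividing curves. So $L'$ lowers this number by two, which means that its arc on $\partial Q'$ meets three distinct curves. Hence $L'=K_\tau$ for some $\tau$.
\end{proof}

\subsection{A gluing theorem}\label{sec:gluing}

\begin{theorem}\label{thm:gluing}
Let $\Sigma\subset M$ be a closed convex surface with a thick dividing set. Suppose that $Z_0=M\setminus\Sigma$ is tight, and that it cannot be written as $X\cdot U_\sigma$ for any dividing curve $\sigma$ on either side of the cut. Then $M$ is tight.
\end{theorem}

We use superscripts $\pm$ to indicate the side of the cut to which a layer is attached. Layers on opposite sides commute. A \emph{down move} is a move of the form
\[
X\cdot U_\sigma^{\pm}\longrightarrow X\cdot K_\sigma^{\mp},
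\]
and an \emph{up move} is its inverse. These operations use only the cut manifold and the correspondence between the dividing curves on its two sides, so we identify states for which these data are isomorphic. An up move preserves tightness, because $X\cdot U_\sigma\subset X\subset X\cdot K_\sigma$.

\begin{lemma}\label{lem:diamond}
Let $Z$ be a tight state with a thick dividing set, and suppose that it has down moves to $Z_1$ and $Z_2$, with $Z_1$ tight. Then either $Z_1=Z_2$, or $Z_1$ and $Z_2$ have down moves to a common state.
\end{lemma}

\begin{proof}
Exchanging the sides if necessary, write $Z=X\cdot U_\sigma^+$ and $Z_1=X\cdot K_\sigma^-$.

Suppose first that the second move is on the same side, so that $Z=Y\cdot U_\tau^+$ and $Z_2=Y\cdot K_\tau^-$.
\begin{itemize}
\item If $\sigma=\tau$, then $X=Y$ by cancellation, and $Z_1=Z_2$.
\item If $\sigma$ and $\tau$ are neighbours, then $X=Z\cdot K_\tau^+=Y\cdot U_\tau^+K_\tau^+$ is overtwisted. This is impossible, since $X\subset Z$.
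\item If $\sigma$ and $\tau$ are distant, then one of them has a neighbour that is distant from the other, because each cuff carries at least six curves. Say that $\sigma'$ is a neighbour of $\sigma$ and is distant from $\tau$; the other case is symmetric. Then
\[
X=Z\cdot K_{\sigma'}^+=Y\cdot K_{\sigma'}^+U_\tau^+=C\cdot U_\tau^+,\qquad\text{where } C=Y\cdot K^+_{\sigma'}.
\]
So $Z=C\cdot U_\sigma^+U_\tau^+$, and $Y=C\cdot U_\sigma^+$ by cancellation. Both $Z_1$ and $Z_2$ have down moves to $C\cdot K_\sigma^-K_\tau^-$.
\end{itemize}

Now suppose that $Z=Y\cdot U_\tau^-$ and $Z_2=Y\cdot K_\tau^+$. Let $\sigma'$ be a neighbour of $\sigma$, and put $C=Y\cdot K_{\sigma'}^+$. Then $X=Z\cdot K^+_{\sigma'}=C\cdot U_\tau^-$, and $Y=C\cdot U_\sigma^+$ by cancellation. Thus
\[
Z_1=C\cdot U_\tau^-K_\sigma^-\qquad\text{and}\qquad Z_2=C\cdot U_\sigma^+K_\tau^+.
\]
Since $Z_1$ is tight, $\sigma\ne\tau$. If the curves are neighbours, then $Z_1=C=Z_2$. If they are distant, then both states have down moves to $C\cdot K_\sigma^-K_\tau^+$.
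\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Let $\mathcal U$ be the set of states obtained from $Z_0$ by up moves alone. These states are tight and have thick dividing sets.

We claim that every down move from a state $Z\in\mathcal U$ lands in $\mathcal U$, and we argue by induction on the number of dividing curves. By hypothesis, $Z_0$ has no down moves. Any other $Z\in\mathcal U$ has a down move to some $Z_1\in\mathcal U$. Let $Z\to Z_2$ be any down move. By Lemma~\ref{lem:diamond}, either $Z_2=Z_1$, or $Z_1$ and $Z_2$ have down moves to a common state $Z_3$. In the latter case, the inductive hypothesis for $Z_1$ gives $Z_3\in\mathcal U$. As $Z_2$ is obtained from $Z_3$ by an up move, it also lies in $\mathcal U$. This proves the claim.

By Lemma~\ref{lem:bypasses}, an arbitrary move from a state in $\mathcal U$ is trivial, a down move, an up move, or a down move followed by an up move. So $\mathcal U$ is closed under all moves, and Proposition~\ref{prop:states} shows that $M$ is tight.
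\end{proof}

\subsection{Folding and drilling}\label{sec:drilling}
Recall that an $S^1$-invariant contact structure on $F\times S^1$ is determined up to isotopy by the multicurve in $F$ over which the circles are Legendrian \cite{Lu,Gi01}. The boundary has one dividing curve over each gap between consecutive endpoints of the multicurve. A horizontal surface is convex and is divided by the multicurve, so a boundary-parallel arc gives a bypass along a $\sigma$-arc, where $\sigma$ lies over the gap that the arc encloses \cite[Proposition 3.18]{Ho00}.

Let $c$ be a non-isolating curve in $\partial N$ that is disjoint from the dividing set, and realise it as a circle of singularities. Over a neighbourhood of $c$, an invariant collar of $\partial N$ has the form $R\times S^1$, where $R$ is a rectangle containing a single vertical arc. We modify this piece in one of two ways, keeping the bottom and the sides of $R$ fixed.
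\begin{itemize}
\item To \emph{fold}, add a boundary-parallel arc at the top of $R$. This creates two dividing curves parallel to $c$.
\item To \emph{drill}, remove a disc from $R$, and take one arc from the bottom to the hole and eleven arcs from the hole to the top. This creates ten dividing curves parallel to $c$, and a new boundary torus with twelve dividing curves.
\end{itemize}
A folded manifold contains $N$. It also embeds in $N$, because joining the two arcs above $R$ restores a single vertical arc.

Now let $N$ be as in Theorem~\ref{thm:closing}. We modify it in six rounds, each along a non-isolating system of curves.

In the first round, fold along non-separating curves so that all regions become planar. In the second, fold along curves that cut each region with more than three boundary components into pairs of pants, each of which meets the boundary of that region. All regions are now annuli or pairs of pants. Next, assign each curve that has no neighbour to an adjacent pair of pants, and fold along a parallel curve inside it. Treating one curve in each pair of pants at a time, this takes three rounds. Every dividing curve now borders an annulus.

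In the last round, make the characteristic foliation $S^1$-invariant near the annular regions and drill along the core of each of them. Call the result $N^\circ$. It contains $N$, and its boundary is thick.

\begin{lemma}\label{lem:nocaps}
If $N$ is tight, then $N^\circ\cdot K_\sigma$ is tight for every dividing curve $\sigma$ of $\partial N^\circ$.
\end{lemma}

\begin{proof}
Consider one drilling. Number the arcs $0,1,\dots,11$ in order around the hole, where $0$ is the arc from the bottom. We can complete the picture to a rectangle with a single vertical arc in two ways:
\begin{enumerate}
\item fill the hole with the chords $(0,1),(2,3),\dots,(10,11)$, and join the pairs $(1,2),\dots,(9,10)$ above the top;
\item fill the hole with the chords $(1,2),\dots,(9,10),(11,0)$, and join the pairs $(2,3),\dots,(10,11)$ above the top.
\end{enumerate}
Completing every drilling in either way recovers the folded manifold, which is tight.

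Suppose that $\sigma$ was created by a drilling. It lies over a gap, on the hole or on the top, which one of the two completions encloses by a boundary-parallel arc. So $N^\circ\cdot K_\sigma$ embeds in the folded manifold.

Any other curve $\sigma$ bordered an annulus that was drilled. It is therefore a neighbour of a new curve $\tau$ that lies over the gap $(1,2)$ or $(10,11)$ on the top. Fill the hole of this drilling with the chords that include that pair. The result is tight, contains $N^\circ$, and has the form $X\cdot U_\tau$. Hence $N^\circ\cdot K_\sigma\subset X\cdot U_\tau K_\sigma=X$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
Cut each pair of pants in $\partial N^\circ$ into two hexagons by three seams, and continue the seams across the annuli. Cut each torus in the same way by two curves transverse to its dividing set. Reflection in the seams is an orientation-reversing diffeomorphism of $\partial N^\circ$ that preserves every dividing curve and every region. Use it to glue $N^\circ$ to a second copy of $N^\circ$ with the opposite coorientation, and call the result $M$.

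Since $N\subset M$, the manifold $M$ is overtwisted if $N$ is. If $N$ is tight, then so is $N^\circ$. By Lemmas~\ref{lem:nocaps} and \ref{lem:relations}(1), neither copy of $N^\circ$ has the form $X\cdot U_\sigma$. Theorem~\ref{thm:gluing} now shows that $M$ is tight.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given an instance of the problem in Theorem~\ref{thm:MM}, construct $N$ as in Proposition~\ref{prop:reduction}. It is connected, and its boundary has no spherical components. If $\partial N$ has a contractible dividing curve, then $N$ is overtwisted, and we output a fixed overtwisted open book. Otherwise we output a diagram for the manifold $M$ of Theorem~\ref{thm:closing}, which takes polynomial time by Lemma~\ref{lem:sizeM}. In either case, the output is overtwisted if and only if the answer to the instance is yes.
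\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:giroux}]
Let $\xi_0$ be the overtwisted structure on $S^3$ that is homotopic to the standard plane field. By Eliashberg's classification \cite{El}, $(M,\xi)$ is contactomorphic to $(M,\xi)\#(S^3,\xi_0)$ if and only if $\xi$ is overtwisted. Taking the connected sum with a fixed diagram therefore reduces overtwistedness to the contactomorphism problem.

By the space hierarchy theorem, there is then a constant $c'>0$ such that this problem cannot be solved in space $2^{O(n^{c'})}$. Fix $c<c'$, and suppose that for all large $n$, any two diagrams of size at most $n$ for the same contact manifold are connected through diagrams of size at most $2^{n^c}$. Whether two diagrams differ by a single elementary isotopy, arc slide or stabilisation along an arc drawn in the diagram can be checked in polynomial space. Guessing the sequence one diagram at a time would thus solve the problem nondeterministically in space $2^{O(n^c)}$. By Savitch's theorem the same bound would hold deterministically, which is a contradiction.
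\end{proof}

The second argument applies equally to any other set of moves that can be recognised in polynomial space.

\appendix
\section{The sizes of the diagrams}

This appendix checks that the constructions above take polynomial time. We rely on the following observation. If a manifold is given by a diagram, then its boundary is obtained by compressing $\Sigma$ along $\beta$. The attaching data for further handles can be kept off the compressing discs, and so can be drawn directly on the diagram. Suppose that we attach a pattern of handles, taken from a fixed finite list, over each of a family of disjoint discs or annuli of polynomial total length. Then the size of the diagram grows polynomially. The same is true after a bounded number of such rounds.

\begin{lemma}\label{lem:sizeN}
A diagram for the manifold $N$ of Proposition~\ref{prop:reduction} can be computed in polynomial time.
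\end{lemma}

\begin{proof}
The program has linearly many vertices, so there are polynomially many gates and wires. Each gate is a $0$-handle whose dividing curve and switches are read off from the planar graphs in Lemma~\ref{lem:gates}. The counters and the detector have fixed diagrams. Finally, every wire is the same fixed pattern of handles: three $1$-handles join corresponding chords, and two $2$-handles fill in the disc between them.
\end{proof}

\begin{lemma}\label{lem:sizeM}
A diagram for the manifold $M$ of Theorem~\ref{thm:closing} can be computed in polynomial time from a diagram for $N$.
\end{lemma}

\begin{proof}
In each of the six rounds, the required curves can be found in polynomial time and with polynomial length. Non-separating curves can be selected from a pants decomposition \cite{CL}. In a planar region, we join the boundary components by a tree, order them cyclically around it, and take the curves that enclose the first $j$ of them. The remaining curves are parallel to dividing curves.

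Each system is non-isolating, so we can join both sides of each of its curves $c$ to the dividing set by disjoint arcs that follow a spanning forest. After pushing the dividing set along these arcs, $c$ has an annular neighbourhood that meets the dividing set in one boundary-parallel arc on each side. The curve can be Legendrian realised within this annulus. A fold or a drilling is then a fixed contact cobordism over the annulus, and so is a fixed pattern of handles. Hence $N^\circ$ has a diagram of polynomial size.

Turned upside down, the handles of the second copy of $N^\circ$ are attached to $\partial N^\circ$. The $1$-handles are attached at the images of its compressing discs, and the $2$-handles along the images of its $\alpha$-curves. The dividing curves and seams have polynomial length, and they cut $\partial N^\circ$ into discs that the reflection permutes. In each of these discs we superimpose two plane graphs of polynomial size, which can be done with polynomially many crossings. The result is the required diagram for $M$.
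\end{proof}

\end{document}
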